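\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak{m}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\LIP}{\mathrm{LIP}}
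\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Ricci curvature and Removability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a lower bound on the Ricci curvature extends across a singular set of codimension greater than two.
More precisely, under the usual bound on volume growth, the metric completion of a connected weighted Riemannian manifold with $\Ric_N\ge K$ is an $\RCD(K,N)$ space if the $p$-capacity of its singular set is $o(p-2)$ as $p\downarrow2$.
This fails for $O(p-2)$.
No doubling property, Poincar\'e inequality or model for the metric near the singular set is assumed.
As a first consequence, finite branched covers of such spaces, in particular their orientation covers, satisfy the same Ricci bound.
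As a second, the metric completion of every singular K\"ahler-Einstein metric on a compact klt K\"ahler space is a noncollapsed $\RCD$ space, as conjectured by Sz\'ekelyhidi and Guo-Song.
Finally we deduce that the smooth locus of a projective klt variety with numerically trivial canonical class has virtually abelian fundamental group.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $(M,g)$ be a connected smooth $n$-dimensional Riemannian manifold without boundary, in general incomplete, with a measure $\meas=e^{-V}\mathrm{vol}_g$, where $V\in C^\infty(M)$.
We denote its metric completion by $(\Mbar,\dist)$, extend $\meas$ by zero, and call $\Mbar\setminus M$ the \textit{singular set}.
We write $B_R$ for the ball of radius $R$ in $M$ about a fixed point.
The subject of this paper is the following question: if the Bakry-\'Emery tensor satisfies $\Ric_N\ge K$ on $M$, when is $(\Mbar,\dist,\meas)$ an $\RCD(K,N)$ space?

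The question arises in the study of orientability.
Honda defined orientations of Ricci limit spaces, collapsed or not, and showed that an orientation of the smooth part extends across a singular set of zero $2$-capacity \cite[subsection 6.5]{Honda1}.
If the smooth part is not orientable, one would like to work on its orientation cover.
Brena-Bru\`e-Pigati asked, for noncollapsed $\RCD$ spaces, whether the completion of this cover keeps the Ricci bound \cite{BBP}.
The cover has the right curvature where it is smooth, but nothing is known in advance about its geometry at the branch points.
The same difficulty appears for K\"ahler-Einstein metrics on singular varieties, which are constructed on the smooth locus.

Zero $2$-capacity is enough for orientations, but it is not enough for Ricci bounds.
Consider
\begin{equation}\label{eq:football}
M_\alpha=(0,\pi)\times(\R/\alpha\Z),\qquad g=\mathrm{d}t^2+\sin^2t\,\mathrm{d}\theta^2,\qquad \alpha>2\pi .
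\end{equation}
The curvature is $1$ and the singular set consists of two points of zero $2$-capacity.
The tangent cone at either point contains a line and does not split, so $\overline{M}_\alpha$ is not $\RCD(K,N)$ for any $K$ and any finite $N$.
For $p>2$ the $p$-capacity of the two points is $O(p-2)$.
We will see that any improvement of this rate is sufficient.

\begin{definition}[Thin singular set]\label{def:thin}
We say that $M$ has a \textit{thin singular set} if for every $R>0$, every compact $A\subset M$ and every $\epsilon>0$ there exist $p\in(2,3]$ and a compactly supported Lipschitz function $\chi:M\to[0,1]$ such that $\chi=1$ on $A$ and
\begin{equation}\label{eq:thin}
\int_{B_R}|\nabla\chi|^p\dm\le\epsilon\,(p-2).
\end{equation}
\end{definition}

We also need the growth bound which is part of the definition of $\RCD$ spaces: for some $C>0$,
\begin{equation}\label{eq:growth}
\meas(B_R)\le Ce^{CR^2}\qquad\text{for all }R>0.
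\end{equation}

\begin{theorem}[Removability]\label{thm:main}
Let $K\in\R$ and $N\in[n,\infty]$.
Assume that $\Ric_N\ge K$ on $M$, that \eqref{eq:growth} holds, and that $M$ has a thin singular set.
Then $(\Mbar,\dist,\meas)$ is an $\RCD(K,N)$ space.
If $V=0$ and $N=n$, then $\meas=\mathcal H^n$, so this space is noncollapsed.
\end{theorem}

The singular set is thin in each of the following situations (Lemma \ref{lem:criteria} and Remark \ref{rem:hausdorff}):
\begin{enumerate}
\item $\Mbar$ is proper, and on bounded sets the $r$-neighborhood of the singular set has measure $o(r^2)$;
\item $M$ is the complement, in a closed manifold, of a compact set of Hausdorff dimension less than $n-2$, the metric $g$ is uniformly equivalent to a smooth metric on the closed manifold, and $V=0$.
\end{enumerate}
By \eqref{eq:football}, and its products with spheres, neither $o(r^2)$ nor ``less than $n-2$'' can be replaced by its borderline version.

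Let us compare this with earlier work.
Honda reduced the $\RCD$ property of almost smooth compact spaces essentially to the Lipschitz continuity of eigenfunctions \cite{Honda2}.
That continuity is the hard part.
It was established for stratified spaces by Bertrand-Ketterer-Mondello-Richard \cite{BKMR}, and for certain conical and $L^\infty$ singularities by Dai-Wang-Wang-Wei \cite{DWWW}.
The best general result known to us is due to Antonelli-Sz\'ekelyhidi \cite{AS}, who treat $L^\infty$ metrics whose singular set has Assouad codimension greater than $3-\frac1{n-1}$.
Theorem \ref{thm:main} lowers the threshold to the optimal value $2$.
It also removes all assumptions on the shape of the metric, and this is what makes the applications below possible.

The first application returns to orientability.

\begin{theorem}[Branched covers and orientations]\label{thm:cover}
Let $M$ be as in Theorem \ref{thm:main}.
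\begin{enumerate}
\item The completion of every connected finite cover of $M$ is an $\RCD(K,N)$ space.
\item $\Mbar$ is orientable in the sense of \cite{Honda1} if and only if $M$ is orientable. If it is not, then $\Mbar$ is the quotient of an orientable $\RCD(K,N)$ space by an isometric involution.
\end{enumerate}
\end{theorem}

This answers the question of \cite{BBP} for spaces which are smooth away from a thin set, without any noncollapsing assumption.
It also restricts the cross sections of tangent cones, in the spirit of \cite[Corollary 1.4]{Honda1}.

\begin{corollary}\label{cor:cone}
Let $C(Z)$ be a tangent cone of a noncollapsed limit of $n$-manifolds with $|\Ric|\le n-1$, where $n\ge3$.
Then every connected finite cover of the regular part of $Z$ has degree at most $\mathcal H^{n-1}(\mathbf S^{n-1})/\mathcal H^{n-1}(Z)$.
In particular $Z$ is orientable if its volume is more than half that of the unit sphere.
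\end{corollary}

Next we turn to K\"ahler geometry.
By Eyssidieux-Guedj-Zeriahi \cite{EGZ} (see \cite{BBEGZ} for the Fano case), a singular K\"ahler-Einstein metric on a compact klt space is a smooth metric on the smooth locus with bounded local potentials.
It was conjectured by Sz\'ekelyhidi \cite{Sz} and by Guo-Song \cite{GS} that its metric completion is a noncollapsed $\RCD$ space.
They proved this when the metric has suitable approximations on a resolution, and Fu-Guo-Song proved it for projective threefolds \cite{FGS}.
We prove it in general.

\begin{theorem}[Singular K\"ahler spaces]\label{thm:kahler}
Let $X$ be a connected compact normal K\"ahler space of complex dimension $k$ such that $K_X$ is $\mathbf Q$-Cartier, and let $\omega_0$ be a K\"ahler form on $X$.
Let $\omega=\omega_0+\ddb\varphi$ be a smooth K\"ahler metric on $X_\reg$ with $\varphi$ bounded and $\Ric(\omega)\ge K\omega$.
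Then the metric completion of $(X_\reg,\omega)$, with the measure $\mathcal H^{2k}$, is a noncollapsed $\RCD(K,2k)$ space.
In particular this holds for every singular K\"ahler-Einstein metric on a compact klt K\"ahler space.
\end{theorem}

The conjectures in \cite{Sz,GS} also predict that the completion is homeomorphic to $X$.
We do not address that assertion.

Finally, Theorem \ref{thm:main} applies to some infinite covers.
This allows us to run the Cheeger-Gromoll argument \cite{CG} on singular Calabi-Yau varieties.

\begin{theorem}[Fundamental groups]\label{thm:pi1}
Let $X$ be a complex projective klt variety with $K_X\equiv0$.
Then $\pi_1(X_\reg)$ is virtually abelian.
It is finite if the augmented irregularity of $X$ vanishes, that is, if $H^1(X',\R)=0$ for every connected normal finite cover $X'\to X$ which is \'etale over $X_\reg$.
\end{theorem}

This is the abelianity conjecture for singular Calabi-Yau varieties; see Greb-Guenancia-Kebekus \cite{GGK} for the problem and for partial results.
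The passage from the $\RCD$ property to fundamental groups was used in dimension three by Fu-Guo-Song-Wang \cite{FGSW}.
Our proof also relies on Braun's theorem \cite{Braun} that the regional fundamental groups of klt singularities are finite.

\subsection{Organization of the paper}
We first explain the proof of Theorem \ref{thm:main}.
As in \cite{Honda2}, the point is to show that the solution of
\begin{equation}\label{eq:linear}
u-\tau\Delta u=f,\qquad f\in C_c^\infty(M),
\end{equation}
is Lipschitz.
If Bochner's inequality is tested against a cut-off function $\chi$ times a power of $|\nabla u|$, the error term is
\begin{equation}\label{eq:error}
\int|\nabla u|^{\sigma}|\nabla\chi|^2\dm .
\end{equation}
Even with the refined Kato inequality one needs $\sigma>\frac{n-2}{n-1}$.
At distance $r$ from the singular set $|\nabla u|$ could be as large as $1/r$, so this method needs codimension greater than $2+\frac{n-2}{n-1}=3-\frac1{n-1}$.

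The idea is to change the equation where the gradient is large.
We solve a quasilinear equation which agrees with \eqref{eq:linear} where $|\nabla v|\le4$, and which behaves like the $(1+\beta)$-Laplace equation where $|\nabla v|$ is large.
Bochner's formula keeps its sign for such equations, and the error term becomes
\[
\frac1\beta\int|\nabla v|^{2\beta}|\nabla\chi|^2\dm ,
\]
where $\beta>0$ is as small as we like.
The energy bounds $\nabla v$ in $L^1$, so by H\"older's inequality this error is controlled by the left side of \eqref{eq:thin} and the factor $1/(p-2)$.
Thus the region $\{|\nabla v|>4\}$ disappears as the cut-off is removed, and the limit is a Lipschitz solution of the linear equation.

Bochner formulas for quasilinear operators and the truncation of a nonlinearity are classical tools.
The formal limit $\beta=0$ has linear growth, like the total variation problem, for which preservation of Lipschitz bounds on convex Euclidean domains is known \cite{CCN}.
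What is new here is the use of nearly linear growth to remove a singular set for the Laplacian.

Section 2 contains preliminaries.
In Section 3 we give criteria for thinness and identify the Sobolev space of $\Mbar$.
Section 4 contains the Lipschitz estimate and the proof of Theorem \ref{thm:main}.
Sections 5, 6 and 7 treat orientability, K\"ahler spaces and fundamental groups, respectively.

\section{Preliminaries}
The letters $c,C$ denote positive constants which may change from line to line.
We write $\LIP_c(M)$ for the compactly supported Lipschitz functions on $M$.

\subsection{Weighted manifolds}
We put $\dive Z=\dive_gZ-\langle\nabla V,Z\rangle$ and $\Delta=\dive\nabla$.
Thus $\Delta$ is nonpositive, which is opposite to the convention of \cite{Honda1}.
Let
\[
\Ric_\infty=\Ric_g+\Hess V,\qquad \Ric_N=\Ric_\infty-\frac{\mathrm dV\otimes \mathrm dV}{N-n},
\]
where $V$ is required to be constant if $N=n$.
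If $\Ric_N\ge K$, then $\Ric_\infty\ge K$, and for smooth $u$
\begin{equation}\label{eq:bochner}
\Delta\frac{|\nabla u|^2}2-\langle\nabla u,\nabla\Delta u\rangle-K|\nabla u|^2\ \ge\ \max\Big\{|\Hess u|^2,\frac{(\Delta u)^2}N\Big\}.
\end{equation}

Regard the covariant derivative of a vector field $Z$ as the endomorphism $e\mapsto\nabla_eZ$.
Commuting derivatives gives
\[
\dive(\nabla_YZ)=\tr(\nabla Y\circ\nabla Z)+\langle Y,\nabla\dive Z\rangle+\Ric_\infty(Y,Z).
\]
Hence, if $Z$ is smooth and $Y$ is Lipschitz with compact support,
\begin{equation}\label{eq:identity}
\int\Big(\tr(\nabla Y\circ\nabla Z)+\langle Y,\nabla\dive Z\rangle+\Ric_\infty(Y,Z)\Big)\dm=0 .
\end{equation}

We denote by $W^{1,2}(M)$ the space of $u\in L^2(\meas)$ whose distributional gradient on $M$ is in $L^2(\meas)$.

\subsection{$\RCD$ spaces}
Let $(\mathcal X,\dist,\meas)$ be a complete separable metric space with a measure of full support.
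Its Cheeger energy is the $L^2$-relaxation of $u\mapsto\frac12\int(\mathrm{lip}\,u)^2\dm$ from Lipschitz functions, and $H^{1,2}(\mathcal X)$ is the domain of this energy.
We use the following characterization \cite{AGS,EKS,AMS}; see also \cite{CM}.
The space is $\RCD(K,N)$ if and only if:
\begin{enumerate}
\item[(R1)] the growth bound \eqref{eq:growth} holds;
\item[(R2)] the Cheeger energy is a quadratic form, whose generator we denote by $\Delta$;
\item[(R3)] every $u\in H^{1,2}(\mathcal X)$ with $|\nabla u|\le1$ a.e.\ has a $1$-Lipschitz representative;
\item[(R4)] for all $u\in D(\Delta)$ with $\Delta u\in H^{1,2}(\mathcal X)$, and all $h\in D(\Delta)$ with $h\ge0$ and $h,\Delta h\in L^\infty$,
\begin{equation}\label{eq:BE}
\int\frac{|\nabla u|^2}2\Delta h\dm\ge\int h\Big(\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2+\frac{(\Delta u)^2}N\Big)\dm .
\end{equation}
\end{enumerate}

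For finite $N$, an $\RCD(K,N)$ space is proper and geodesic, and satisfies the Bishop-Gromov inequality \cite{Sturm}.
An $\RCD(0,N)$ space which contains a line is the product of $\R$ with an $\RCD(0,N-1)$ space or a point \cite{Gigli}.
An $\RCD(K,n)$ space is \textit{noncollapsed} if $\meas=\mathcal H^n$.
In a noncollapsed $\RCD(0,n)$ space, balls have at most Euclidean volume \cite{DPG}.

\subsection{Quasilinear equations}\label{sub:reg}
Let $1<q<\infty$.
Consider, in a Euclidean domain, an equation $\sum_i\partial_i\mathcal A_i(x,Dv)=b(x,v)$ with smooth $\mathcal A$ and $b$.
Assume that $\mathcal A(x,0)=0$ and that, locally uniformly in $x$, the matrix $D_\xi\mathcal A$ is symmetric with eigenvalues comparable to $(1+|\xi|)^{q-2}$, and $|D_x\mathcal A|\le C(1+|\xi|)^{q-2}|\xi|$.
Then every bounded weak solution in $W^{1,q}$ is locally $C^{1,\alpha}$ \cite[Theorem 1]{Tolksdorf}.
It is therefore smooth, by difference quotients and Schauder theory.
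We need only this qualitative statement.

\section{Thin singular sets}
In this section we assume \eqref{eq:growth}.
No curvature bound is used.

\subsection{Criteria}
\begin{lemma}\label{lem:criteria}
$M$ has a thin singular set in each of the following cases.
\begin{enumerate}
\item There is a $1$-Lipschitz function $\delta:M\to(0,\infty)$ such that, for every $R$, the sets $\{\delta\ge r\}\cap\overline B_R$ are compact and $\meas(\{\delta<r\}\cap B_R)=o(r^2)$ as $r\downarrow0$.
\item There is a smooth proper function $\psi:M\to(-\infty,0]$ such that
\begin{equation}\label{eq:psi}
\Delta\psi\in L^1(\meas),\qquad\int\Delta\psi\dm=0,\qquad|\nabla\psi|\le Ce^{-C\psi}.
\end{equation}
\end{enumerate}
In case (2) we also have
\begin{equation}\label{eq:annulus}
\int_{\{-2T<\psi<-T\}}|\nabla\psi|^2\dm=o(T)\qquad\text{as }T\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
In case (1) put $\psi=\log\delta$.
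In both cases let
\[
\chi_T=\min\{1,(2+\psi/T)_+\},\qquad T\ge1.
\]
Then $\chi_T=1$ on any given compact set for large $T$, and $|\nabla\chi_T|\le e^{CT}$.
We claim that
\begin{equation}\label{eq:oT}
\int_{B_R}|\nabla\chi_T|^2\dm=o(1/T).
\end{equation}
In case (1), summing over integers $l$ gives
\[
T^2\int_{B_R}|\nabla\chi_T|^2\dm\le\sum_{T-1\le l\le2T}e^{2l+2}\,\meas\big(\{\delta<e^{-l}\}\cap B_R\big)=o(T).
\]
In case (2), $\chi_T$ has compact support, and by dominated convergence
\[
T\int|\nabla\chi_T|^2\dm=\int\langle\nabla\chi_T,\nabla\psi\rangle\dm=-\int\chi_T\Delta\psi\dm\longrightarrow0 .
\]
This proves \eqref{eq:oT}, and also \eqref{eq:annulus}.

Now take $p=2+1/T$.
Then $|\nabla\chi_T|^p\le e^C|\nabla\chi_T|^2$, so $\int_{B_R}|\nabla\chi_T|^p\dm=o(p-2)$.
In case (1) we obtain compact support by multiplying $\chi_T$ by a Lipschitz function with bounded support which equals $1$ on $B_R$ and on the given compact set.
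\end{proof}

\begin{remark}\label{rem:hausdorff}
Let $M$ be the complement of a compact set $\Sigma$ of Hausdorff dimension less than $n-2$ in a closed connected manifold, let $g$ be uniformly equivalent to a smooth background metric, and let $V=0$.
Fix $p\in(2,3]$ with $\mathcal H^{n-p}(\Sigma)=0$.
Cover $\Sigma$ by finitely many background balls of small radii $r_i$ with $\sum r_i^{n-p}$ small.
The minimum $\chi$ of the standard cut-off functions which vanish on these balls satisfies $\int|\nabla\chi|^p\dm\le C\sum r_i^{n-p}$.
Hence the singular set is thin.
\end{remark}

\begin{lemma}[Coverings]\label{lem:covering}
Let $\Pi:\widetilde M\to M$ be a connected covering, with the lifted metric and weight.
Assume that, for every $R$, the restriction of $\Pi$ to the ball $\widetilde B_R\subset\widetilde M$ about a fixed point is at most $Ce^{CR}$-to-one.
If $M$ has a thin singular set, then so does $\widetilde M$, and $\widetilde M$ satisfies \eqref{eq:growth}.
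\end{lemma}

\begin{proof}
Choose the base points so that $\Pi(\widetilde B_R)\subset B_R$.
For $h\ge0$ the integral of $h\circ\Pi$ over $\widetilde B_R$ is at most $Ce^{CR}\int_{B_R}h\dm$.
This gives \eqref{eq:growth} on $\widetilde M$, and it gives \eqref{eq:thin} for the functions $\chi\circ\Pi$, after $\epsilon$ is decreased by a factor depending only on $R$.

The restriction of $\Pi$ to a closed ball is proper.
Indeed, if $x_j$ is a bounded sequence and $\Pi(x_j)\to y\in M$, then the distance from $x_j$ to $\Pi^{-1}(y)$ tends to zero, and $\Pi^{-1}(y)$ has finitely many points in each ball.
So we obtain compact support by multiplying $\chi\circ\Pi$ by a function with bounded support, as in the previous proof.
\end{proof}

\subsection{Cut-off functions and the Sobolev space}
For the rest of this section, and in Section 4, $M$ has a thin singular set.

\begin{lemma}\label{lem:cutoff}
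There exist $\zeta_j\in\LIP_c(M)$ with values in $[0,1]$, functions $G_j\ge0$, and numbers $R_j\to\infty$ and $p_j\in(2,3]$ such that $\zeta_j=1$ on any given compact set for large $j$, and
\begin{equation}\label{eq:cutoff}
|\nabla\zeta_j|^2\le2G_j^2+2R_j^{-2},\qquad\|G_j\|_{L^2}\to0,\qquad\frac{\|G_j\|_{L^{p_j}}^2}{p_j-2}\to0 .
\end{equation}
In particular
\begin{equation}\label{eq:vanish}
\int h|\nabla\zeta_j|^2\dm\to0\qquad\text{for every }h\in L^1\cap L^\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $A_j$ be a compact exhaustion of $M$, and choose $R_j\to\infty$ with $A_j\subset B_{R_j}$.
Let $\rho_j:M\to[0,1]$ be $R_j^{-1}$-Lipschitz, equal to $1$ on $B_{R_j}$ and to $0$ outside $B_{2R_j}$.
Take $\chi_j$ and $p_j$ from Definition \ref{def:thin} for $2R_j$, $A_j$ and some $\epsilon_j\le1$.
Put $\zeta_j=\chi_j\rho_j$ and $G_j=1_{B_{2R_j}}|\nabla\chi_j|$.
By H\"older's inequality, and since $s^{-s/2}\le2$ for $s\in(0,1]$,
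\[
\|G_j\|_{L^2}^2\le\big(1+\meas(B_{2R_j})\big)\epsilon_j^{2/3},\qquad
\frac{\|G_j\|_{L^{p_j}}^2}{p_j-2}\le\epsilon_j^{2/3}(p_j-2)^{-(p_j-2)/p_j}\le2\epsilon_j^{2/3}.
\]
It remains to choose $\epsilon_j$ small enough.
\end{proof}

\begin{proposition}\label{prop:sobolev}
The space $C_c^\infty(M)$ is dense in $W^{1,2}(M)$, and nonnegative elements of $W^{1,2}(M)$ are limits of nonnegative elements of $C_c^\infty(M)$.
Moreover $H^{1,2}(\Mbar)=W^{1,2}(M)$, the Cheeger energy is $\frac12\int|\nabla u|^2\dm$, and $\Mbar$ satisfies (R1), (R2) and (R3).
\end{proposition}

\begin{proof}
Bounded functions are dense in $W^{1,2}(M)$.
If $u$ is bounded, then $\zeta_ju\to u$ in $W^{1,2}(M)$ by \eqref{eq:vanish}.
Mollification now gives the density statements.

The set $M$ is open in $\Mbar$ and has full measure, so the slope of a Lipschitz function on $\Mbar$ equals $|\nabla u|$ a.e.
The functional $\frac12\int|\nabla u|^2\dm$, with domain $W^{1,2}(M)$, is lower semicontinuous in $L^2$.
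Hence it is at most the Cheeger energy.
The opposite inequality follows from the density of $C_c^\infty(M)$, whose elements are Lipschitz on $\Mbar$.
This proves (R2), and (R1) is \eqref{eq:growth}.

Finally, a function with $|\nabla u|\le1$ a.e.\ has a representative which is locally $1$-Lipschitz on $M$.
Since $\dist$ is the length distance of $M$, this representative is $1$-Lipschitz and extends to $\Mbar$.
\end{proof}

\section{Lipschitz estimate and removability}
In this section we assume in addition that $\Ric_N\ge K$.
We fix $\tau>0$ with $\tau|K|\le1/4$.

\subsection{An equation with nearly linear growth}
Fix a smooth function $\kappa:[0,\infty)\to[0,1]$ which equals $1$ on $[0,4]$ and $0$ on $[8,\infty)$.
For $\beta\in(0,1/6]$ define $a=a_\beta$ by
\[
a(t)=t\quad\text{on }[0,4],\qquad\frac{ta'(t)}{a(t)}=\beta+(1-\beta)\kappa(t)\quad\text{for }t>0 .
\]
Then $a$ is smooth, it is a multiple of $t^\beta$ on $[8,\infty)$, and
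\begin{equation}\label{eq:a}
a(t)\le t,\qquad0<a'(t)\le\frac{a(t)}t,\qquad a(t)\le8t^\beta\quad(t\ge1).
\end{equation}
Let $\Phi(t)=\int_0^ta$.
We have $\Phi(t)=t^2/2$ on $[0,4]$ and $\Phi(t)\ge t$ on $[2,\infty)$.

Fix $f\in C_c^\infty(M)$ with $|\nabla f|\le1$, and let $\Omega$ be a relatively compact open subset of $M$ containing $\supp f$.
The functional
\[
\mathcal J(v)=\int_\Omega\Big(\tau\Phi(|\nabla v|)+\frac12(v-f)^2\Big)\dm
\]
is strictly convex and coercive on $W_0^{1,1+\beta}(\Omega)\cap L^2(\Omega)$, so it has a unique minimizer $v$.
Truncation shows that $|v|\le\|f\|_{L^\infty}$.
Write $w=|\nabla v|$, and $\nu=\nabla v/w$ where $w>0$.
The Euler-Lagrange equation is
\begin{equation}\label{eq:EL}
v-\tau\dive Z=f,\qquad Z=\frac{a(w)}w\nabla v .
\end{equation}
The function $a(t)/t$ is constant near $0$, and both $a'(t)$ and $a(t)/t$ are comparable to $(1+t)^{\beta-1}$.
So subsection \ref{sub:reg} applies with $q=1+\beta$, and $v$ and $Z$ are smooth in $\Omega$.

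From $\mathcal J(v)\le\mathcal J(0)$ we obtain
\begin{equation}\label{eq:energy}
\|v\|_{L^2}\le2\|f\|_{L^2},\qquad\int_{\{w\le4\}}w^2\dm\le\Lambda,\qquad\int_{\{w>2\}}w\dm\le\Lambda,
\end{equation}
where $\Lambda=1+\tau^{-1}\|f\|_{L^2}^2$ does not depend on $\beta$ or $\Omega$.

The next inequality is the key step of the paper.

\begin{proposition}\label{prop:key}
For every $\zeta\in\LIP_c(\Omega)$,
\begin{equation}\label{eq:key}
\int_{\{w>4\}}\zeta^2w\dm\le128\,\tau\int_{\{w>2\}}w^{2\beta}\min\Big\{\frac1\beta,\sqrt{2w}\Big\}|\nabla\zeta|^2\dm .
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta(t)=0$ for $t\le2$, and $\eta(t)=t^\beta(1-\sqrt{2/t})$ for $t>2$.
For $t>2$ we have $\eta(t)\le t^\beta$ and $t\eta'(t)=\beta\eta(t)+t^\beta/\sqrt{2t}$.
Together with \eqref{eq:a} this gives
\begin{equation}\label{eq:eta}
\frac{\eta(t)^2a(t)}{t\eta'(t)}\le8t^{2\beta}\min\Big\{\frac1\beta,\sqrt{2t}\Big\}\qquad(t>2).
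\end{equation}
Also $\eta\ge1/4$ on $[4,\infty)$.

The vector field $Y=\zeta^2\eta(w)\nu$ is Lipschitz, has compact support in $\Omega$, and vanishes on $\{w\le2\}$.
In particular $\nabla Y=0$ a.e.\ on that set.
By \eqref{eq:identity} and \eqref{eq:EL},
\begin{equation}\label{eq:tested}
\int_{\{w>2\}}\Big(\langle Y,\nabla v-\nabla f\rangle+\tau\Ric_\infty(Y,Z)\Big)\dm=-\tau\int_{\{w>2\}}\tr(\nabla Y\circ\nabla Z)\dm .
\end{equation}
On $\{w>2\}$ we have $Z=a(w)\nu$.
Since $|\nabla f|\le1$, $a(w)\le w$ and $\tau|K|\le1/4$, the integrand on the left is at least
\begin{equation}\label{eq:left}
\zeta^2\eta(w)\Big(w-1-\frac w4\Big)\ge\frac14\zeta^2\eta(w)\,w .
\end{equation}

For the right side, fix a point with $w>2$ and an orthonormal basis $e_1=\nu,e_2,\dots,e_n$.
Let $H=\Hess v$, so that $\nabla w=H\nu$.
Then $\nabla Z=PH$ and $\nabla(\eta(w)\nu)=QH$, where
\[
P=\mathrm{diag}\Big(a'(w),\frac{a(w)}w,\dots,\frac{a(w)}w\Big),\qquad
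Q=\mathrm{diag}\Big(\eta'(w),\frac{\eta(w)}w,\dots,\frac{\eta(w)}w\Big).
\]
Both matrices are positive.
Discarding nonnegative terms,
\[
\tr(QHPH)=\sum_{i,j}P_{ii}Q_{jj}H_{ij}^2\ge\eta'(w)\sum_iP_{ii}H_{i1}^2=\eta'(w)\langle P\nabla w,\nabla w\rangle .
\]
Therefore
\begin{align*}
\tr(\nabla Y\circ\nabla Z)&=\zeta^2\tr(QHPH)+2\zeta\eta(w)\langle P\nabla w,\nabla\zeta\rangle\\
&\ge\zeta^2\eta'(w)\langle P\nabla w,\nabla w\rangle+2\zeta\eta(w)\langle P\nabla w,\nabla\zeta\rangle\\
&\ge-\frac{\eta(w)^2}{\eta'(w)}\langle P\nabla\zeta,\nabla\zeta\rangle
\ \ge\ -\frac{\eta(w)^2a(w)}{w\eta'(w)}|\nabla\zeta|^2 ,
\end{align*}
where the last step uses $a'(w)\le a(w)/w$.
Inserting this and \eqref{eq:left} in \eqref{eq:tested}, and using \eqref{eq:eta}, we obtain \eqref{eq:key}.
\end{proof}

\subsection{Return to the linear equation}
By Proposition \ref{prop:sobolev}, the Laplacian of $\Mbar$ is the generator of the form $\int|\nabla u|^2\dm$ on $W^{1,2}(M)$.
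Let $J=(1-\tau\Delta)^{-1}$ be its resolvent.

\begin{theorem}[Lipschitz estimate]\label{thm:lip}
For $f\in C_c^\infty(M)$, the function $Jf$ is smooth on $M$ and satisfies $\|\nabla Jf\|_{L^\infty}\le4\|\nabla f\|_{L^\infty}$.
\end{theorem}

\begin{proof}
By linearity it suffices to show that $|\nabla f|\le1$ implies $|\nabla Jf|\le4$.
Take $\zeta_j,G_j,R_j,p_j$ from Lemma \ref{lem:cutoff}, and put
\[
\beta_j=\frac{p_j-2}{2p_j}\in(0,1/6],\qquad\text{so that}\qquad2\beta_j+\frac2{p_j}=1 .
\]
Choose a relatively compact open set $\Omega_j$ containing $\supp\zeta_j\cup\supp f$.
Let $v_j,w_j,Z_j$ be the objects of the previous subsection for $\beta_j$ and $\Omega_j$, extended by zero.

\textbf{Step 1.} For every compact $A\subset M$,
\begin{equation}\label{eq:excess}
\int_{A\cap\{w_j>4\}}w_j\dm\longrightarrow0 .
\end{equation}

We apply \eqref{eq:key} to $\zeta_j$ and insert the first bound in \eqref{eq:cutoff}.
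For the term with $G_j$ we bound the minimum by $1/\beta_j$.
H\"older's inequality and \eqref{eq:energy} give
\[
\frac1{\beta_j}\int_{\{w_j>2\}}w_j^{2\beta_j}G_j^2\dm\le\frac{\Lambda^{2\beta_j}}{\beta_j}\|G_j\|_{L^{p_j}}^2\le6\Lambda\frac{\|G_j\|_{L^{p_j}}^2}{p_j-2}\longrightarrow0 .
\]
For the term with $R_j^{-2}$ we bound the minimum by $\sqrt{2w_j}$.
Since $2\beta_j+\frac12<1$,
\[
R_j^{-2}\int_{\{w_j>2\}}w_j^{2\beta_j}\sqrt{2w_j}\dm\le\sqrt2\,\Lambda R_j^{-2}\longrightarrow0 .
\]
As $\zeta_j=1$ on $A$ for large $j$, this proves \eqref{eq:excess}.

\textbf{Step 2.} A subsequence of $v_j$ converges to $Jf$.

Let $\xi_j=1_{\{w_j\le4\}}\nabla v_j$.
Then $|\xi_j|\le4$, and $\xi_j$ and $v_j$ are bounded in $L^2$ by \eqref{eq:energy}.
Passing to a subsequence, $v_j\rightharpoonup u$ and $\xi_j\rightharpoonup\xi$ weakly in $L^2$, with $|\xi|\le4$.
On $\{w_j\le4\}$ we have $Z_j=\nabla v_j=\xi_j$, and everywhere $|Z_j|\le w_j$.
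So \eqref{eq:excess} shows that
\[
\nabla v_j-\xi_j\to0\qquad\text{and}\qquad Z_j-\xi_j\to0\qquad\text{in }L^1_{\mathrm{loc}}(M).
\]
The first convergence gives $\nabla u=\xi$.
Hence $u\in W^{1,2}(M)$ and $|\nabla u|\le4$.
The second allows us to pass to the limit in \eqref{eq:EL}, which gives
\[
\int\big(uh+\tau\langle\nabla u,\nabla h\rangle\big)\dm=\int fh\dm\qquad\text{for all }h\in C_c^\infty(M).
\]
By Proposition \ref{prop:sobolev} this holds for all $h\in W^{1,2}(M)$, so $u=Jf$.
Smoothness follows from interior elliptic regularity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
In view of Proposition \ref{prop:sobolev}, the $\RCD$ property follows once we check (R4).
In Steps 1 and 2, let $u=Jf$ with $f\in C_c^\infty(M)$, and let $e=|\nabla u|^2/2$.
By Theorem \ref{thm:lip}, $e\in L^1\cap L^\infty$.
Also $\Delta u=(u-f)/\tau\in W^{1,2}(M)$.

\textbf{Step 1.} We have $e\in W^{1,2}(M)$ and
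\begin{equation}\label{eq:hess}
\int|\Hess u|^2\dm\le2\int\big(|\nabla u||\nabla\Delta u|+|K||\nabla u|^2\big)\dm .
\end{equation}

Denote the integral on the right by $I$.
Multiply \eqref{eq:bochner} by $\zeta_j^2$ and integrate.
Since $|\nabla e|\le|\nabla u||\Hess u|$,
\begin{align*}
\int\zeta_j^2|\Hess u|^2\dm&\le I-2\int\zeta_j\langle\nabla\zeta_j,\nabla e\rangle\dm\\
&\le I+\frac12\int\zeta_j^2|\Hess u|^2\dm+2\int|\nabla u|^2|\nabla\zeta_j|^2\dm .
\end{align*}
The last term tends to zero by \eqref{eq:vanish}.
This gives \eqref{eq:hess}, and then $\nabla e\in L^2$ because $\nabla u$ is bounded.

\textbf{Step 2.} Inequality \eqref{eq:BE} holds for $u$.

Let $F=\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2+(\Delta u)^2/N$.
The functions $u$ and $\nabla u$ are bounded and square integrable, so $F\in L^2$.
By \eqref{eq:bochner},
\[
-\int\langle\nabla e,\nabla h\rangle\dm\ge\int hF\dm
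\]
for all nonnegative $h\in C_c^\infty(M)$.
By Step 1 and Proposition \ref{prop:sobolev} this extends to all nonnegative $h\in W^{1,2}(M)$.
If $h\in D(\Delta)$, the left side equals $\int e\,\Delta h\dm$.

\textbf{Step 3.} Inequalities \eqref{eq:BE} and \eqref{eq:hess} hold for all $u\in D(\Delta)$ with $\Delta u\in W^{1,2}(M)$.

Choose $f_j\in C_c^\infty(M)$ converging to $u-\tau\Delta u$ in $W^{1,2}(M)$, and put $u_j=Jf_j$.
The resolvent is a contraction of $W^{1,2}(M)$.
Hence $u_j\to u$ and $\Delta u_j=(u_j-f_j)/\tau\to\Delta u$ in $W^{1,2}(M)$.
Since $h$ and $\Delta h$ are bounded, \eqref{eq:BE} passes to the limit.
So does \eqref{eq:hess}, by weak lower semicontinuity.
Thus $\Mbar$ is an $\RCD(K,N)$ space.

\textbf{Step 4.} If $V=0$ and $N=n$, then $\meas=\mathcal H^n$.

The two measures agree on $M$.
By the Bishop-Gromov inequality, a ball of radius $r\le1$ with center in a fixed bounded subset of $\Mbar$ has measure at least $cr^n$.
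By the $5r$-covering lemma, $\meas$-null sets are therefore $\mathcal H^n$-null.
This applies to $\Mbar\setminus M$. \qed

\section{Orientability and branched covers}
A \textit{test function} is a bounded Lipschitz function $f\in D(\Delta)$ with $\Delta f\in H^{1,2}$.
Following \cite{Honda1}, an \textit{orientation} of $\Mbar$ is a measurable $n$-form $\varpi$ such that $|\varpi|=1$ a.e.\ and
\begin{equation}\label{eq:orientation}
\langle\varpi,f_0\,\mathrm df_1\wedge\cdots\wedge \mathrm df_n\rangle\in H^{1,2}(\Mbar)
\end{equation}
for all test functions $f_0,\dots,f_n$.

\subsection{Proof of Theorem \ref{thm:cover}}
Assertion (1) follows from Lemma \ref{lem:covering} and Theorem \ref{thm:main}.

The first part of (2) is proved as in \cite[subsection 6.5]{Honda1}.
Suppose that $M$ is orientable, and let $\varpi$ be its Riemannian volume form, which is parallel.
Test functions have bounded gradients, and they have square integrable Hessians by \eqref{eq:hess}.
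So the function in \eqref{eq:orientation} belongs to $W^{1,2}(M)=H^{1,2}(\Mbar)$.

Conversely, let $\varpi$ be an orientation of $\Mbar$.
Elements of $C_c^\infty(M)$ are test functions.
Taking $f_1,\dots,f_n$ to be local coordinates, we see that the ratio of $\varpi$ to a local volume form is a $W^{1,2}_{\mathrm{loc}}$ function with values $\pm1$.
It is therefore locally constant, and $\varpi$ orients $M$.

If $M$ is not orientable, its orientation cover is connected and orientable, and it satisfies the hypotheses of Theorem \ref{thm:main}.
Its completion is thus an orientable $\RCD(K,N)$ space.
The deck transformation extends to an isometric involution of the completion, and the quotient is $\Mbar$. \qed

\subsection{Proof of Corollary \ref{cor:cone}}
By Cheeger-Colding \cite{CC}, the regular set of $C(Z)$ is open, connected, of full measure, and a smooth Ricci-flat manifold.
By Cheeger-Naber \cite{CN}, on bounded sets the $r$-neighborhood of its complement has volume $O(r^3)$.
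Let $M=(0,\infty)\times Z_\reg$ be the regular set with the vertex removed.
Lemma \ref{lem:criteria} (1) applies, with $\delta$ the distance to $C(Z)\setminus M$.

A connected cover of $Z_\reg$ of degree $l$ induces a connected cover of $M$ of degree $l$.
By Lemma \ref{lem:covering} and Theorem \ref{thm:main}, its completion is a noncollapsed $\RCD(0,n)$ space.
By connectedness all radial segments converge to a single point of the completion.
The unit ball about that point has volume $l\,\mathcal H^{n-1}(Z)/n$, which is at most the Euclidean value $\mathcal H^{n-1}(\mathbf S^{n-1})/n$.
For the last assertion, apply this to the orientation cover. \qed

\section{Singular K\"ahler spaces}
Let $X,\omega_0,\omega,\varphi$ be as in Theorem \ref{thm:kahler}, and let $M=X_\reg$ with the metric $\omega$.
Since $X$ is normal, $M$ is connected and $\dim X_\sing\le k-2$.
If $X$ is smooth, then $M$ is closed and the results of this section are clear, so we assume that $X_\sing\ne\emptyset$.
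For a K\"ahler metric $\omega'$ we write $\Delta_{\omega'}=\tr_{\omega'}\ddb$, which is a constant multiple of the Riemannian Laplacian.

\subsection{An exhaustion function}
Take a resolution $\pi:Y\to X$ which is a composition of blow-ups over $X_\sing$, such that $E=\pi^{-1}(X_\sing)=\bigcup E_i$ is a simple normal crossing divisor.
We identify $Y\setminus E$ with $M$ and put $\theta=\pi^*\omega_0$.
Let $s_i$ be the canonical section of $\mathcal O(E_i)$.
There are numbers $b_i>0$ and Hermitian metrics on these bundles, with $|s_i|\le1$ and with curvature forms $\Theta_i\in2\pi c_1(E_i)$, such that $\omega_Y=\theta-\sum b_i\Theta_i$ is a K\"ahler form on $Y$.
Put
\[
\psi=\sum b_i\log|s_i|^2 .
\]
This is a smooth proper function $M\to(-\infty,0]$, and on $M$
\begin{equation}\label{eq:ddpsi}
\ddb\psi=\omega_Y-\theta,\qquad|\mathrm d\psi|_{\omega_Y}\le Ce^{-C\psi}.
\end{equation}

\begin{lemma}\label{lem:flux}
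$M$ has finite volume, $\Delta_\omega\psi\in L^1(M,\omega^k)$, and $\int_M\Delta_\omega\psi\;\omega^k=0$.
\end{lemma}

\begin{proof}
The potential $\varphi$ extends to a bounded $\theta$-plurisubharmonic function on $Y$.
By Bedford-Taylor \cite{BT}, $(\theta+\ddb\varphi)^l$ is a closed positive current on $Y$ which is cohomologous to $\theta^l$ and has no mass on $E$.
Hence $\int_M\omega^k$ and $\int_M\omega_Y\wedge\omega^{k-1}$ are finite.
Since $\Delta_\omega\psi\;\omega^k=k(\omega_Y-\theta)\wedge\omega^{k-1}$, the function $\Delta_\omega\psi$ is integrable.
Moreover
\[
\int_M(\omega_Y-\theta)\wedge\omega^{k-1}=\int_Y(\omega_Y-\theta)\wedge\theta^{k-1}=-2\pi\sum b_i\int_{E_i}\theta^{k-1}=0,
\]
because $\pi(E_i)$ has dimension at most $k-2$.
\end{proof}

\subsection{A lower bound for the metric}
To apply Lemma \ref{lem:criteria} (2) we still need a crude bound for $|\nabla\psi|$.
It follows from an estimate of a well-known type, which goes back to Tsuji \cite{Tsuji}; compare \cite{EGZ,BBEGZ,GP}.
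We include a proof in order to cover our exact hypotheses.

We use the Chern-Lu inequality \cite{Lu} in the following form.
Let $\omega',\omega''$ be K\"ahler metrics such that the bisectional curvature of $\omega''$ is bounded above and $\Ric(\omega')\ge-\gamma$, where $\gamma$ is a nonnegative $(1,1)$-form.
Then $S=\tr_{\omega'}\omega''$ satisfies
\begin{equation}\label{eq:CL}
\Delta_{\omega'}\log S\ge-\tr_{\omega'}\gamma-CS,
\end{equation}
where $C$ depends only on the dimension and on the curvature bound for $\omega''$.

\begin{lemma}\label{lem:tsuji}
There are $c,C>0$ such that $\omega\ge c\,e^{C\psi}\omega_Y$ on $M$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We have $\omega^k=e^{u-v}\omega_Y^k$, where $u,v$ are quasi-plurisubharmonic on $Y$, $u\ge C\psi-C$, and $e^{u-v}\in L^{1+\epsilon}(Y)$ for some $\epsilon>0$.

A smooth Hermitian metric on the $\mathbf Q$-line bundle $K_X$ defines a volume form $\mu$ on $M$ with $\Ric(\mu)\le C\omega_0$.
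On $Y$ it has the form $\mu=e^F\prod|s_i|^{2a_i}\omega_Y^k$, with $F$ smooth and $a_i\in\mathbf Q$.
Write $\omega^k=e^{-G-K\varphi}\mu$.
The inequality $\Ric(\omega)\ge K\omega$ says that $\ddb G\ge K\omega_0-\Ric(\mu)\ge-C\omega_0$ on $M$.
Since $X$ is normal, $G$ extends to a quasi-plurisubharmonic function on $X$ \cite{GR}, which we pull back to $Y$.

Choose nonnegative integers $l_i\ge a_i$ and set
\[
u=|K|\varphi+\sum l_i\log|s_i|^2,\qquad v=G+(|K|+K)\varphi-F+\sum(l_i-a_i)\log|s_i|^2 .
\]
Then $\omega^k=e^{u-v}\omega_Y^k$, and $e^{u-v}$ is integrable by Lemma \ref{lem:flux}.
Locally $e^u$ is comparable to $|h|^2$ for a holomorphic function $h$.
The strong openness theorem \cite{GZ} states that if $v$ is plurisubharmonic and $|h|^2e^{-v}$ is integrable near a point, then so is $|h|^2e^{-(1+\epsilon)v}$ for some $\epsilon>0$.
As $Y$ is compact and $u$ is bounded above, we get $e^{u-v}\in L^{1+\epsilon}(Y)$.

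\textbf{Step 2.} Approximation.

By \cite{Demailly} there are smooth functions $u_j\downarrow u$ and $v_j\downarrow v$ with $\ddb u_j\ge-C\omega_Y$ and $\ddb v_j\ge-C\omega_Y$.
We have $e^{u-v_j}\uparrow e^{u-v}$.
So, after replacing $u_j$ by a subsequence, we may assume that $e^{u_j-v_j}\to e^{u-v}$ in $L^{1+\epsilon}$, and of course a.e.
By Yau's theorem \cite{Yau} there are K\"ahler metrics
\[
\omega_j=\theta+j^{-1}\omega_Y+\ddb\varphi_j,\qquad\omega_j^k=c_je^{u_j-v_j}\omega_Y^k,\qquad\sup\varphi_j=0,
\]
where $c_j\to1$.
The form $\theta$ is semipositive with positive volume, and the densities are bounded in $L^{1+\epsilon}$.
Hence $\|\varphi_j\|_{L^\infty}\le C$ \cite{EGZ,DP}.

A subsequence of $\varphi_j$ converges in $L^1$ to a bounded $\theta$-plurisubharmonic function $\varphi'$, which is the decreasing limit of $(\sup_{j\ge l}\varphi_j)^*$ as $l\to\infty$.
Lower bounds for Monge-Amp\`ere measures are preserved under maxima and bounded monotone limits \cite{BT}.
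It follows that $(\theta+\ddb\varphi')^k\ge e^{u-v}\omega_Y^k$, with equality because the total masses agree.
By uniqueness of bounded solutions \cite{EGZ}, $\varphi'-\varphi$ is constant.
So $\omega_j\to\omega$ as currents along the subsequence.

\textbf{Step 3.} The estimate.

We have $\Ric(\omega_j)=\Ric(\omega_Y)-\ddb u_j+\ddb v_j\ge-\gamma_j$, where $\gamma_j=C\omega_Y+\ddb u_j\ge0$.
Put $S=\tr_{\omega_j}\omega_Y$.
By \eqref{eq:CL} and \eqref{eq:ddpsi}, on $M$
\[
\Delta_{\omega_j}(\log S+u_j)\ge-C_0S,\qquad\Delta_{\omega_j}(\psi-\varphi_j)\ge S-k,
\]
with $C_0$ independent of $j$.
Thus the function
\[
H=\log S+u_j+(C_0+1)(\psi-\varphi_j)
\]
satisfies $\Delta_{\omega_j}H\ge S-(C_0+1)k$.
It tends to $-\infty$ along $E$, so it has a maximum in $M$, where $S\le(C_0+1)k$.
Hence $H\le C$ everywhere.
Since $u_j\ge u\ge C\psi-C$, we obtain $S\le Ce^{-C\psi}$, that is, $\omega_j\ge c\,e^{C\psi}\omega_Y$.
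Letting $j\to\infty$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kahler}}
By \eqref{eq:ddpsi} and Lemma \ref{lem:tsuji}, $|\nabla\psi|_\omega\le Ce^{-C\psi}$.
Together with Lemma \ref{lem:flux} this gives \eqref{eq:psi}.
So $M$ has finite volume and a thin singular set, and Theorem \ref{thm:main} applies with $V=0$ and $N=2k$. \qed

\medskip
For the next section we improve Lemma \ref{lem:tsuji} to a uniform bound.
For earlier results of this kind see \cite{GGZ}.

\begin{proposition}[Strict positivity]\label{prop:positive}
There is $c>0$ such that $\omega\ge c\,\omega_0$ on $M$.
\end{proposition}

\begin{proof}
Locally $\omega_0$ is the restriction of a smooth K\"ahler form under an embedding of $X$ in some $\mathbf C^l$.
So its bisectional curvature on $M$ is bounded above.
Let $S=\tr_\omega\omega_0$.
By \eqref{eq:CL} and $\Delta_\omega\varphi=k-S$, there are constants $C_1,C_2$ such that $h=\log S-C_1\varphi$ satisfies $\Delta_\omega h\ge S-C_2$.
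Since $\varphi$ is bounded, there is $h_0$ such that $\Delta_\omega h\ge1$ wherever $h>h_0$.
By Lemma \ref{lem:tsuji}, $h\le C(1+|\psi|)$.

Choose a smooth convex function $\Xi$ which vanishes on $(-\infty,h_0]$ and satisfies $0<\Xi'\le1$ on $(h_0,\infty)$.
Then $\Delta_\omega\Xi(h)\ge\Xi'(h)\ge0$.
Let $\sigma:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\sigma_T=\sigma(\psi/T)$.
By \eqref{eq:annulus} and Lemma \ref{lem:flux},
\[
\int_M|\Delta_\omega\sigma_T|\,\omega^k\le\frac C{T^2}\int_{\{-2T<\psi<-T\}}|\nabla\psi|^2\omega^k+\frac CT\int_{\{\psi<-T\}}|\Delta_\omega\psi|\,\omega^k=o(1/T).
\]
On the compact set $\supp\sigma_T$ we have $0\le\Xi(h)\le CT$.
Therefore
\[
\int_M\sigma_T\,\Xi'(h)\,\omega^k\le\int_M\Xi(h)\,\Delta_\omega\sigma_T\;\omega^k\longrightarrow0 .
\]
Thus $\Xi'(h)=0$ everywhere, so $h\le h_0$ and $S$ is bounded.
\end{proof}

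\section{Fundamental groups of singular Calabi-Yau varieties}
In this section we prove Theorem \ref{thm:pi1}.
Let $X$ be as in that theorem, of dimension $k\ge1$, and let $\omega_0$ be the restriction of the Fubini-Study form under a projective embedding.
The class $K_X$ is torsion \cite[Corollary V.4.9]{Nakayama}.
By \cite[Theorem 7.5]{EGZ} there is a Ricci-flat K\"ahler metric $\omega=\omega_0+\ddb\varphi$ on $M=X_\reg$ with $\varphi$ bounded.
Let $\Pi:\widetilde M\to M$ be the universal cover and let $\Gamma=\pi_1(M)$.

Call an open set $U\subset X$ \textit{good} if $U\cap M$ is connected and has finite fundamental group.
Braun's theorem \cite{Braun} states that the regional fundamental group of a klt singularity is finite.
Since $X$ is normal, this means that every point of $X$ has arbitrarily small good neighborhoods.

\subsection{The universal cover}
\begin{proposition}\label{prop:universal}
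The completion $\mathcal X$ of $\widetilde M$ is an $\RCD(0,2k)$ space.
The group $\Gamma$ acts on $\mathcal X$ isometrically, properly and cocompactly.
\end{proposition}

\begin{proof}
We first check the hypothesis of Lemma \ref{lem:covering}.
In this paragraph and the next, diameters and neighborhoods in $X$ refer to the Fubini-Study distance.
Cover $X$ by finitely many good sets $U_a$, and choose $\delta>0$ such that every set of diameter at most $5\delta$ lies in some $U_a$.
Cover $X$ again by finitely many good sets $V_b$ of diameter less than $\delta$.
A \textit{cell} is a component of some $\Pi^{-1}(V_b\cap M)$.
Cells, and components of the sets $\Pi^{-1}(U_a\cap M)$, are covers of uniformly bounded degree of their images.
By Proposition \ref{prop:positive} there is $r>0$ such that every curve in $M$ of $\omega$-length less than $r$ has diameter less than $\delta$.

Let $W$ be a cell over $V_b$.
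Choose $U_a$ containing the $2\delta$-neighborhood of $V_b$, and let $W'$ be the component of $\Pi^{-1}(U_a\cap M)$ which contains $W$.
A curve of length less than $r$ starting in $W$ stays in $W'$.
Any cell which contains its endpoint lies over $U_a$, and hence lies in $W'$.
The number of cells in $W'$ is uniformly bounded, because its degree is.
So the $r$-neighborhood of a cell is covered by a bounded number of cells.
By induction $\widetilde B_R$ is covered by at most $Ce^{CR}$ cells, and $\Pi$ is at most $Ce^{CR}$-to-one on it.

We saw in Section 6 that $M$ has finite volume and a thin singular set.
By Lemma \ref{lem:covering} and Theorem \ref{thm:main}, $\mathcal X$ is an $\RCD(0,2k)$ space, and in particular it is proper.
The group $\Gamma$ acts freely and isometrically on $\widetilde M$, and its orbits there meet each ball in a finite set.
So the extended action on $\mathcal X$ is proper.

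It remains to show that $M$ has finite diameter.
The space $\Mbar$ is $\RCD(0,2k)$ and has finite measure.
If $\dist(x,y)=R\ge2$, the annulus $B_{R+1}(y)\setminus B_{R-1}(y)$ contains $B_1(x)$.
The Bishop-Gromov inequality at $y$ then gives $\meas(B_1(x))\le CR^{-1}\meas(\Mbar)$, so $R$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pi1}}
We follow \cite{CG}.
By the splitting theorem, $\mathcal X=\R^l\times\mathcal Z$, where $\mathcal Z$ contains no line.
All lines of $\mathcal X$ are then parallel to $\R^l$, so isometries of $\mathcal X$ preserve the product structure.
Thus the isometry group of $\mathcal Z$ is cocompact.
A noncompact proper geodesic space with cocompact isometry group contains a line, so $\mathcal Z$ is compact.

It follows that $\Gamma$ acts properly and cocompactly on $\R^l$.
By Bieberbach's theorem, $\Gamma$ has a subgroup of finite index which is an extension of $\Z^l$ by a finite group.
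Such a group is finitely generated and has finite commutator subgroup, so its center has finite index.
Hence $\Gamma$ is virtually abelian.

Suppose that $\Gamma$ is infinite.
Then $l\ge1$, and some connected finite cover $M'\to M$ has $H^1(M',\R)\ne0$.
Extend it to a finite cover $X'\to X$ with $X'$ normal, and let $\iota:M'\to X'$ be the inclusion.
Every point of $X'$ has arbitrarily small neighborhoods whose intersection with $M'$ is a connected cover of $U\cap M$ for a good set $U$.
These intersections have finite fundamental group.
Hence $\iota_*\R=\R$ and $R^1\iota_*\R=0$, and the Leray spectral sequence gives $H^1(X',\R)=H^1(M',\R)\ne0$.
This proves the second assertion. \qed

\end{document}
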